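# Nadel's multiplier ideal sheaves come from optimal destabilizing divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Futaki and Sano proved that on a toric Fano manifold the multiplier ideal subvariety of the continuity method is not contained in certain half-spaces of the moment polytope. We replace this by an exact description, valid for every Fano manifold without a Kähler–Einstein metric and for every initial metric. The multiplier ideal sheaves are those of the linear system of sections vanishing to maximal order along a divisor that computes the stability threshold. The limit volume measure has support equal to the centre of that divisor. In the K-unstable case the volume measures converge without passing to a subsequence, and the support of the limit is Zhuang's minimal optimal destabilizing centre.

## 1. Introduction

Let $X$ be an $n$-dimensional Fano manifold with no Kähler–Einstein metric. Put $L=-K_X$, $V=L^n$, $R_k=H^0(X,kL)$, $N_k=\dim R_k$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Fix any Kähler form $\omega\in c_1(X)$. Norms of sections refer to a metric on $L$ with curvature $\omega$, and $\Omega$ is the probability volume form with Ricci form $\omega$. Write $\omega_u=\omega+dd^cu$ and $\mathrm{MA}(u)=V^{-1}\omega_u^n$. The continuity method is
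$$\mu_t:=\mathrm{MA}(\varphi_t)=e^{-t\varphi_t}\Omega .\tag{1.1}$$

Let $v$ be a nontrivial real valuation on $X$ with finite log discrepancy $A(v)$. Denote by $c(v)\subsetneq X$ the closure of its centre, and set
$$T(v)=\sup_{k\ge1,\ 0\ne f\in R_k}\frac{v(f)}k,\qquad S(v)=\lim_{k\to\infty}\frac1{kN_k}\max_{\text{bases }(f_j)\text{ of }R_k}\sum_j v(f_j).$$
Both numbers are finite, and the stability threshold is $\delta=\inf_v A(v)/S(v)$ [BJ]. We call $v$ *optimal* if $A(v)=\delta S(v)$. A prime divisor $E$ over $X$ is identified with $\operatorname{ord}_E$. The sections of maximal vanishing order form the space
$$W_k(v)=\{f\in R_k: v(f)\ge kT(v)\}.$$

In our situation $\delta\le1$, and (1.1) is solvable for $0<t<\delta$. Moreover $\operatorname{osc}\varphi_t\to\infty$ as $t\to\delta$ [S1, BBJ, CRZ]. A *blow-up limit* is a pair $(\psi,\mu)$ such that, for some sequence $t_j\to\delta$,
$$\varphi_{t_j}-\sup\varphi_{t_j}\to\psi\ \text{ in }L^1,\qquad \mu_{t_j}\to\mu\ \text{ weakly}.$$
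Every sequence $t_j\to\delta$ has a subsequence with a blow-up limit. Nadel's multiplier ideal sheaves [N1], in the formulation of [DK], are $\mathcal I(\gamma\psi)$ for $\frac n{n+1}<\gamma<1$. Their zero sets $\mathcal V$ are the *multiplier ideal subvarieties*.

### Previous results

* Nadel [N2, Prop. 4.1] proved that $\operatorname{supp}\mu\subset\mathcal V$. Tosatti [To] obtained locally uniform decay of the volume forms outside a possibly larger subvariety.
* Futaki and Sano [FS, Thm. 1.2] treated toric $X$ with invariant $\omega$. If the Futaki invariant $\mathrm{Fut}(v_\xi)$ of a toric vector field is positive, the moment image of $\mathcal V$ is not contained in $\{y:\langle y,\xi\rangle\le0\}$.
* Li [L1, L2] computed the maximal existence time for toric $X$ from a distinguished boundary point $Q$ of the polytope. For a particular invariant $\omega$, he described the reparametrized limit metric in terms of the face containing $Q$.
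* The strongest general description of $\psi$ that I know is due to McCleerey and Tosatti [MT], and uses Székelyhidi's partial $C^0$ estimate [S2]. They prove that $\psi=\frac1m\log\sum|\sigma_a|^2+O(1)$ for *some* sections $\sigma_a$. Away from the common zeros of these sections, $\omega_\psi^n=0$ and $\mu=0$. Neither the sections nor the support of $\mu$ are identified.
* On the algebraic side, optimal divisors exist [BLZ, LXZ]. For $\delta<1$, Zhuang [Zh, Thm. 1.5] proved that there is a unique subvariety $Z$ which is the centre of an optimal valuation and lies in the centre of every optimal valuation.

### New results

**Theorem A.** *Let $X$ be any Fano manifold without a Kähler–Einstein metric, $\omega$ any initial metric, and $(\psi,\mu)$ any blow-up limit. There are an optimal prime divisor $E$ over $X$ and an integer $m\geq1$ with the following properties.*

1. *For every positive multiple $k$ of $m$ and every basis $(\sigma_a)$ of $W_k(E)$,*
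$$\psi=\frac1k\log\sum_a|\sigma_a|^2+O(1).$$
*Hence, for every $\gamma>0$, the sheaf $\mathcal I(\gamma\psi)$ is the algebraic multiplier ideal $\mathcal J\big(\frac\gamma k\cdot|W_k(E)|\big)$.*
2. *$\operatorname{supp}\mu=c(E)$. In particular the support is an irreducible subvariety. Its proper subvarieties have $\mu$-measure zero.*
3. *The zero set of $\mathcal I(\gamma\psi)$ contains $c(E)$ for every $\gamma\ge\frac n{n+1}\delta$.*

This gives a valuative form of the expectation in [FS] that the multiplier ideal should always destabilize $X$.

For a nonzero ideal sheaf $I$, write $|I|^2=\sum|f_a|^2$, where the sections $f_a\in R_l$ generate $I\otimes L^l$.

**Theorem B.** *Suppose that $\delta<1$. For every initial metric:*

1. *The divisor in Theorem A has centre $Z$.*
2. *The whole family $\mu_t$ converges weakly as $t\to\delta$, and the limit has support exactly $Z$.*
3. *$\int_X|I_Z|^2\,d\mu_t\le C(\delta-t)$ for $0<t<\delta$.*

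*The rate in (3) is sharp for toric $X$ with invariant $\omega$.*

Now let a compact torus with Lie algebra $\mathfrak k$ act holomorphically on $X$ and preserve $\omega$. As in [FS], an element $\xi\in J\mathfrak k$ defines a holomorphic vector field $v_\xi$. The moment map $\mathbf m$ is normalized by $\langle\mathbf m,\xi\rangle=-\operatorname{div}_\Omega v_\xi$. If some $\mathrm{Fut}(v_\xi)$ is nonzero, then $\delta<1$.

**Corollary C.** *Suppose that $\delta<1$, and define $Q$ by $\langle Q,\xi\rangle=\frac{\delta}{(1-\delta)V}\mathrm{Fut}(v_\xi)$. Every multiplier ideal subvariety $\mathcal V$ contains $Z$, and*
$$Q\in\operatorname{relint}\mathbf m(Z)\subset\mathbf m(\mathcal V).$$
*If $X$ is toric and the torus is the full one, $Z$ is the orbit closure corresponding to the smallest face containing $Q$.*

Since $\mathrm{Fut}(v_\xi)>0$ gives $\langle Q,\xi\rangle>0$, this contains the theorem of Futaki and Sano and removes its toric hypothesis.

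**Corollary D.** *If $\delta<1$ and $Z$ is a divisor, the singularity type of $\psi$ is independent of the sequence $t_j$ and of $\omega$. In particular, for every initial metric:*

1. *On $\mathbb P^2$ blown up at one point, with exceptional curve $C_0$, we have $\mathcal I(\gamma\psi)=\mathcal O(-\lfloor2\gamma\rfloor C_0)$.*
2. *On $\mathbb P^2$ blown up at two points, let $C_1,C_2$ be the exceptional curves and $C_0$ the third $(-1)$-curve. Then $\omega_{\varphi_t}\to3[C_0]+2[C_1]+2[C_2]$ as currents. For $\frac23<\gamma<1$ we have $\mathcal I(\gamma\psi)=\mathcal O(-2C_0-C_1-C_2)$.*

The second surface is the case left undetermined in [FS, Rem. 1.4]. Independence of the sequence is asked for in [MT, §5]. I do not prove it when $\operatorname{codim}Z\ge2$ or $\delta=1$.

**Method.** We replace the sequence $\varphi_{t_j}$ by an algebraic arc of Bergman metrics on which the twisted Mabuchi functional at $t=\delta$ is bounded. Boundedness forces equality in a chain of valuative inequalities, and this equality case determines $\psi$ and the support of $\mu$. The use of arcs and of logarithmic singularities of energy functionals follows [Do, Pa, BHJ, DR]. The filtration obtained by comparing two lattices is modelled on [BX], and the use of bases compatible with two filtrations on [AZ].

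## 2. Tools

We use the following published results.

**(T1) Convexity** [Be]. Let $U(x,r)$, with $r=\operatorname{Re}\zeta$, be locally bounded and $\omega$-psh on the product of $X$ with a vertical strip. Then $r\mapsto-\log\int_Xe^{-U(\cdot,r)}\Omega$ is convex.

**(T2) Partial $C^0$ estimate** ([S2]; in this form, [MT, §2 and proof of Prop. 4.2]). For a basis $b=(s_a)$ of $R_m$ put $u_b=\frac1m\log\sum|s_a|^2$. There are $m$, $C$ and bases $b_t$ such that, for $\delta/2\le t<\delta$,
$$|u_{b_t}-\varphi_t|\le C,\qquad \omega_{u_{b_t}}\le C\omega_{\varphi_t}.$$
One may replace $m$ by a multiple, so we take $mL$ very ample.

**(T3) Deligne pairings.** Let $\mathcal Y\to\Sigma$ be a flat projective morphism of varieties of relative dimension $n$. Assume that $\Sigma$ is smooth and that the morphism is smooth over a dense Zariski open set $\Sigma^\circ$. Let $\mathcal M,\mathcal L_1,\dots,\mathcal L_n$ be smooth hermitian line bundles on $\mathcal Y$. Let $\sigma$ be a rational section of $\mathcal M$ with no zeros or poles over $\Sigma^\circ$. Then, locally on $\Sigma$,
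$$\int_{\mathcal Y_b}\log|\sigma|^2\,c_1(\mathcal L_1)\wedge\dots\wedge c_1(\mathcal L_n)=\log|g(b)|^2+\text{a continuous function},$$
where $g$ is rational with no zeros or poles on $\Sigma^\circ$. Indeed, $\sigma$ trivializes the Deligne pairing over $\Sigma^\circ$, and the left side is the logarithm of the squared norm of this trivialization. The Deligne metric is continuous by [Mo, Thm. A]. If $\Sigma$ is a curve and $\Sigma^\circ=\Sigma\setminus\{0\}$, then $\operatorname{ord}_0g=\operatorname{div}\sigma\cdot\mathcal L_1\cdots\mathcal L_n$ (see [BHJ, DR]).

**(T4)** [JM, Thm. A]. Let $\mathfrak b_\bullet$ be a graded sequence of nonzero ideals on $X$ with $\operatorname{lct}(\mathfrak b_\bullet):=\sup_pp\operatorname{lct}(\mathfrak b_p)<\infty$. Then there is a valuation $v$ with $\inf_pv(\mathfrak b_p)/p=1$ and $A(v)=\operatorname{lct}(\mathfrak b_\bullet)$.

**(T5)** Since $\delta\le1$, every optimal valuation $v$ is quasi-monomial [BLX], and $\operatorname{gr}_v\bigoplus_kR_k$ is finitely generated [LXZ, Thm. 1.1].

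The next lemma is a standard perturbation argument; compare [LXZ].

**Lemma 2.1.** *If $v$ is optimal, there is an optimal prime divisor $E$ with $c(E)=c(v)$ and $W_k(E)=W_k(v)$ for all $k$.*

*Proof.* Write $v=v_\xi$ as a monomial valuation in regular parameters $y_1,\dots,y_r$ at a scheme point $\eta$ of a log smooth model, with $\mathbb Q$-linearly independent positive weights $\xi$. Expanded in $\kappa(\eta)[[y]]$, each nonzero section $f$ has a unique term of lowest weight. Call its exponent $\alpha(f)$.

Choose $f_a\in R_{k_a}$ whose classes generate the graded ring. For all $\xi'$ in a neighbourhood of $\xi$, each $f_a$ has the same unique lowest term. The same then holds for all monomials in the $f_a$.

Choose monomials $g_1,\dots,g_{N_k}$ whose classes form a basis of $\operatorname{gr}_vR_k$. Their lowest terms are linearly independent over $\mathbb C$, so
$$v_{\xi'}\Big(\sum x_jg_j\Big)=\min_{x_j\ne0}\langle\xi',\alpha(g_j)\rangle\qquad(x_j\in\mathbb C).$$
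Thus $S(v_{\xi'})$ is linear in $\xi'$ near $\xi$, as is $A(v_{\xi'})$. The function $A-\delta S$ is nonnegative and vanishes at $\xi$, so it vanishes near $\xi$.

The formula also shows that $W_k(v_{\xi'})$ is spanned by those $g_j$ which involve only generators maximizing $\langle\xi',\alpha(f_a)/k_a\rangle$. At $\xi'=\xi$, distinct rational vectors $\alpha(f_a)/k_a$ give distinct values. So the set of maximizing generators is constant near $\xi$. A nearby rational $\xi'$ gives the required divisor. ∎

## 3. Two consequences of convexity

The proof in [FS] rests on an identity for vector fields. The following inequality replaces it and applies to all divisors over $X$. Bergman rays are used in a similar way in [RTZ].

**Proposition 3.1.** *For every nonzero ideal $I$ there is $c>0$ such that, for all prime divisors $E$ over $X$ and all $0<t<\delta$,*
$$c\,(1-t)\operatorname{ord}_E(I)\int_X|I|^2d\mu_t\le A(E)-tS(E).$$

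*Proof.* Put $q=|I|^2$, defined by sections of $lL$, and $a=\operatorname{ord}_E(I)$. Choose $\epsilon>0$ with $(1-\epsilon l)\omega\ge\epsilon\,dd^c\log(1+q)$. The function $\log(1+e^{ar}q)$ is $l\omega$-psh on $X\times\mathbb C$. Hence
$$g_r=\epsilon\log\frac{1+e^{ar}q}{1+q}$$
is $\omega$-psh there.

Fix $t$. Choose a basis $(s_j)$ of $R_k$ which is orthonormal for $\int|s|^2e^{-k\varphi_t}d\mu_t$ and compatible with the filtration by $\operatorname{ord}_E$. With $a_j=\operatorname{ord}_Es_j$, we have $\sum a_j/(kN_k)\to S(E)$. Put
$$u_r=\frac1k\log\Big(\frac1{N_k}\sum_je^{a_jr}|s_j|^2\Big),\qquad\Phi(r)=-\log\int_Xe^{-tu_r-(1-t)g_r}\Omega .$$
By (T1), $\Phi$ is convex.

Take a polydisc around a general point of $E=\{y_1=0\}$ on a smooth model. On the tube $\{|y_1|^2\le e^{-r}\}$, both $u_r$ and $g_r$ are bounded above independently of $r\ge0$. The pullback of $\Omega$ is comparable to $|y_1|^{2A(E)-2}$ times Lebesgue measure, so the tube has measure at least $c'e^{-A(E)r}$. Hence $\Phi(r)\le A(E)r+O(1)$, and convexity gives $\Phi'(0)\le A(E)$.

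By the Bergman kernel asymptotics, $\rho_k=N_k^{-1}\sum|s_j|^2e^{-k\varphi_t}$ tends to $1$ uniformly. We have $g_0=0$ and
$$e^{-tu_0}\Omega=\rho_k^{-t/k}\mu_t,\qquad\dot u_0=\frac{\sum a_j|s_j|^2e^{-k\varphi_t}}{kN_k\rho_k}\ge0 .$$
Letting $k\to\infty$ in $\Phi'(0)\le A(E)$ gives
$$tS(E)+(1-t)\epsilon a\int\frac q{1+q}\,d\mu_t\le A(E).$$
Take $c=\epsilon/(1+\max q)$. ∎

For smooth Kähler potentials $u$ define
$$\mathcal E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j},$$
$$D_t(u)=-\log\int e^{-tu}\Omega-t\mathcal E(u),\qquad M_t(u)=\int\Big(\log\frac{\mathrm{MA}(u)}\Omega+tu\Big)\mathrm{MA}(u)-t\mathcal E(u).$$
Both $D_t$ and $M_t$ are invariant under adding constants, and $M_t\ge D_t$ by Jensen's inequality. Since $\mathcal E(u)\ge\int u\,\mathrm{MA}(u)$, the functional $M_t$ is nonincreasing in $t$. Put $F(t)=D_t(\varphi_t)=-t\mathcal E(\varphi_t)$.

**Lemma 3.2.** *(a) $F(t)=\inf D_t\le0$.*

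*(b) Suppose that $\delta<1$ and $f\in C^\infty(X,\mathbb R)$. Put*
$$F(t,\epsilon)=\inf_u\Big[-\log\int e^{-tu-\epsilon f}\Omega-t\mathcal E(u)\Big].$$
*There are $C,\epsilon_0>0$, independent of $t$, such that for $|\epsilon|\le\epsilon_0$,*
$$-C\epsilon^2\le F(t,\epsilon)-F(t)-\epsilon\int f\,d\mu_t\le0 .$$

*Proof.* We prove (b). The same argument with $f=0$ and $g_r=0$ needs no assumption on $\delta$, and gives the well-known statement (a), since $D_t(0)=0$.

The upper bound follows by taking $u=\varphi_t$ and using Jensen's inequality.

For the lower bound, put $g_r=\epsilon rf+C\epsilon^2r^2$. By Cauchy–Schwarz, this function is $(1-\delta)\omega$-psh on $X\times\{0<r<1\}$ if $C$ is large and $\epsilon_0$ is small. Given $u$, let $(u_r)_{0\le r\le1}$ be the weak geodesic from $\varphi_t$ to $u$. It is Lipschitz in $r$, and $\mathcal E(u_r)$ is affine (see [Be]). By (T1),
$$\Phi(r)=-\log\int e^{-tu_r-g_r}\Omega-t\mathcal E(u_r)$$
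is convex. Concavity of $\mathcal E$ gives $\mathcal E(u_r)-\mathcal E(u_0)\le\int(u_r-u_0)\,d\mu_t$. Therefore $\Phi'(0^+)\ge\epsilon\int f\,d\mu_t$, and $\Phi(1)\ge F(t)+\epsilon\int f\,d\mu_t$. Take the infimum over $u$. ∎

## 4. Reduction to an algebraic arc

Fix $m$ as in (T2), put $N=N_m$, and let $B\cong GL_N$ be the variety of bases of $R_m$. For $b=(s_a)\in B$ and a multi-index $\mathbf a=(a_0<\dots<a_n)$, let
$$J_{\mathbf a}(b)=\sum_p(-1)^ps_{a_p}\,ds_{a_0}\wedge\dots\wedge\widehat{ds_{a_p}}\wedge\dots\wedge ds_{a_n}\in H^0\big(X,K_X+(n+1)mL\big).$$
These sections have no common zero, because $b$ defines an embedding. The formula for the Fubini–Study volume form reads
$$\log\frac{\mathrm{MA}(u_b)}\Omega=\log\sum_{\mathbf a}|J_{\mathbf a}(b)|^2-(n+1)m\,u_b+\text{const}.\tag{4.1}$$

**Proposition 4.1.** *There is a smooth projective compactification $\bar B$ of $B$ such that:*

* *the map $B\to\mathbb P(R_m^{\oplus N})$ extends to a morphism on $\bar B$;*
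* *the map $b\mapsto\mathrm{MA}(u_b)$ extends weakly continuously to $\bar B$;*
* *the function $b\mapsto M_\delta(u_b)$ extends to a continuous function $\bar B\to(-\infty,+\infty]$.*

*Proof.* The graphs of $x\mapsto([s_a(x)],[J_{\mathbf a}(b)(x)])$ define a morphism from $B$ to a Hilbert scheme of $X\times\mathbb P\times\mathbb P'$, where $\mathbb P$ and $\mathbb P'$ are projective spaces. Choose $\bar B$ with simple normal crossing boundary so that this morphism and $B\to\mathbb P(R_m^{\oplus N})$ both extend. Let $\mathcal Y\to\bar B$ be the resulting flat family. Its total space is integral, since its generic fibre is.

The fibres form a continuous family of cycles. So the pushforward to $X$ of $(m^nV)^{-1}\omega_{FS,\mathbb P}^n\wedge[\mathcal Y_b]$ is a continuous extension of $\mathrm{MA}(u_b)$.

Over $B$, the tuple $(s_a)$ is a nowhere vanishing section of $mL\otimes\mathcal O_{\mathbb P}(-1)$ with squared norm $e^{mu_b}$. Likewise $(J_{\mathbf a})$ is a nowhere vanishing section of $((n+1)m-1)L\otimes\mathcal O_{\mathbb P'}(-1)$. By (4.1), (T3) applies to every term of $M_t(u_b)$. Near any point of $\bar B$ we get
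$$M_t(u_b)=\sum_ia_i(t)\log|z_i|^{-2}+\text{a continuous function},$$
where the $z_i$ define the boundary components and the $a_i(t)$ are affine in $t$. For $0<t<\delta$ we have $M_t\ge F(t)>-\infty$, so $a_i(t)\ge0$. Hence $a_i(\delta)\ge0$. ∎

Apply (T2) with $u=u_{b_t}$. By (1.1),
$$\log\frac{\mathrm{MA}(u)}\Omega+tu=\log\frac{\mathrm{MA}(u)}{\mu_t}+t(u-\varphi_t)\le C.$$
Also $|\mathcal E(u)-\mathcal E(\varphi_t)|\le C$. With Proposition 4.1 and Lemma 3.2(a), this gives
$$-C_1\le M_\delta(u_{b_t})\le M_t(u_{b_t})\le F(t)+C_2\le C_2\qquad(\delta/2\le t<\delta).\tag{4.2}$$

Now fix a blow-up limit $(\psi,\mu)$. Pass to a subsequence with $b_{t_j}\to b_\infty\in\bar B$. Let $(s_a^0)$ represent the image of $b_\infty$ in $\mathbb P(R_m^{\oplus N})$, and let $\nu=\lim\mathrm{MA}(u_{b_{t_j}})$. By (T2),
$$\psi=\frac1m\log\sum_a|s_a^0|^2+O(1),\qquad\nu\le C\mu.\tag{4.3}$$
The $s_a^0$ have a common zero, since otherwise $\operatorname{osc}\varphi_{t_j}$ would be bounded. In particular $b_\infty\notin B$.

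**Lemma 4.2.** *$\mu(Y)=\nu(Y)$ for every Zariski closed set $Y\subsetneq X$.*

*Proof.* Let $\eta$ be smooth and $\omega$-psh. Integration by parts, with $dd^c\eta=\omega_\eta-\omega$, gives
$$\Big|\int\eta\,\big(\mathrm{MA}(u)-\mathrm{MA}(u')\big)\Big|\le2n\|u-u'\|_\infty .$$
By (T2), $|\int\eta\,d(\mu-\nu)|\le C$ with $C$ independent of $\eta$. Take $\eta_r=\frac1l\log(|I_Y|^2+e^{-lr})$, where $|I_Y|^2$ is defined by sections of $lL$. As $r\to\infty$, the functions $\eta_r/r$ converge boundedly to $-\mathbf 1_Y$. Dividing the estimate by $r$ proves the claim. ∎

Choose a smooth pointed curve $(\Gamma,0)$ and a morphism $\Gamma\to\bar B$ which sends $0$ to $b_\infty$ and $\Gamma\setminus\{0\}$ into $B$. After shrinking $\Gamma$, let $z$ be a uniformizer at $0$ with no other zeros or poles. Multiplying by a power of $z$, we obtain regular families of sections $s_a(z)$, which form a basis for $z\neq0$. We may assume that $s_a(0)=s_a^0$. Write $u_z$ for the corresponding potential.

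By (4.2), the extension of $M_\delta$ is finite at $b_\infty$. Proposition 4.1 therefore gives
$$M_\delta(u_z)=O(1),\qquad\mathrm{MA}(u_z)\to\nu\qquad(z\to0).\tag{4.4}$$

## 5. From the arc to an optimal valuation

### 5.1. The slope of the arc

Identify $X$ with $X\times\{0\}$. Let $\mathfrak a$ and $\mathfrak j$ be the ideals on $X\times\Gamma$ generated by the $s_a$ and by the $J_{\mathbf a}$. Both are trivial away from $X$. Let $\pi:\mathcal X\to X\times\Gamma$ be a projective log resolution of $\mathfrak a$, $\mathfrak j$ and $X$ which is an isomorphism away from $z=0$. Write
$$\mathcal X_0=\sum_{i\ge0}d_iE_i,\qquad\mathfrak a\mathcal O_{\mathcal X}=\mathcal O(-mD),\qquad\mathcal L=\pi^*L-D,$$
where $E_0$ is the strict transform of $X$. The bundle $m\mathcal L$ is generated by the $s_a$. Put $Z_i=\pi(E_i)\subset X$ and
$$w_i=d_i^{-1}\operatorname{ord}_{E_i},\qquad\tau_i=w_i(D),\qquad A_i=A_{X\times\Gamma}(w_i)-1,$$
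$$c_i=\frac{d_i\,\mathcal L^n\cdot E_i}V,\qquad e=\frac1{(n+1)V}\sum_{j=0}^nD\cdot\mathcal L^j\cdot(\pi^*L)^{n-j}.$$
Then $\tau_0=A_0=0$, $c_i\ge0$ and $\sum c_i=1$. Let $P=\{i:c_i>0\}$. For $i\in P$, the map $E_i\to\mathbb P^{N-1}$ is generically finite.

Let $\theta$ be the pullback to $\mathcal X$ of $\frac1m\omega_{FS}$. By (4.4),
$$\nu=V^{-1}\sum_{i\in P}d_i\,\pi_*(\theta^n|_{E_i}).\tag{5.1}$$
For $i\in P$, the smooth measure $\theta^n|_{E_i}$ is positive on a dense Zariski open set. So the $i$-th summand has support $Z_i$ and gives no mass to proper subvarieties of $Z_i$.

**Lemma 5.1.** $\displaystyle\sum_{i\in P}c_i\big(A_i-\delta(\tau_i-e)\big)=0$.

*Proof.* We first claim that, for $i\in P$,
$$(n+1)m\tau_i-w_i(\mathfrak j)=A_i.\tag{5.2}$$
Near a general point of $E_i=\{y=0\}$, write $z=y^{d_i}$ and $s_a=y^{md_i\tau_i}\tilde s_a$. The expression $J_{\mathbf a}$ is homogeneous of degree $n+1$ under multiplication of the tuple by a function. Hence
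$$\pi^*(dz\wedge J_{\mathbf a}(s))=d_i\,y^{(n+1)md_i\tau_i+d_i-1}\,dy\wedge J_{\mathbf a}(\tilde s).$$
By generic finiteness, some $J_{\mathbf a}(\tilde s)$ restricts to a nonzero form on $E_i$. So the least order of these top-degree forms along $E_i$ is $(n+1)md_i\tau_i+d_i-1$. This order also equals $\operatorname{ord}_{E_i}\mathfrak j+A_{X\times\Gamma}(E_i)-1$. This proves (5.2).

Now apply (T3) to $\mathcal X\to\Gamma$, using (4.1) and (5.2). Up to bounded terms,
$$\mathcal E(u_z)=e\log|z|^2,\qquad\int u_z\mathrm{MA}(u_z)=\sum c_i\tau_i\log|z|^2,$$
$$\int\log\frac{\mathrm{MA}(u_z)}\Omega\,\mathrm{MA}(u_z)=-\sum c_iA_i\log|z|^2 .$$
The sum in the lemma is thus the coefficient of $\log|z|^{-2}$ in $M_\delta(u_z)$. It vanishes by (4.4). ∎

### 5.2. Lattices

In the rest of this section, $k$ is a positive multiple of $m$. Put $\mathcal O=\mathcal O_{\Gamma,0}$ and
$$\Lambda_k=\{\tilde f\in R_k\otimes\mathcal O:\ w_i(\tilde f)\ge k\tau_i\text{ for all }i\}.$$
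This is the module of sections of $k\mathcal L$ over $\mathcal O$. Let $\ell_k$ be its colength in $R_k\otimes\mathcal O$. Then
$$\ell_k=e\,kN_k+O(k^n).\tag{5.3}$$
To see this, complete $\Gamma$ and add the same multiple of a fibre to $\mathcal L$ and $\pi^*L$, so that both become nef. Their higher cohomology then has dimension $O(k^n)$. Riemann–Roch gives (5.3), because $(\pi^*L)^{n+1}-\mathcal L^{n+1}=(n+1)Ve$.

We also have
$$e>0.\tag{5.4}$$
Indeed, let $\mathfrak m$ be the maximal ideal in $X\times\Gamma$ of a common zero of the $s_a^0$. Elements of $\Lambda_k$ lie in the integral closure of $\mathfrak a^{k/m}$, hence in $\mathfrak m^{k/m}$. Since $mL$ is very ample, $R_k\otimes\mathcal O$ surjects onto $\mathcal O_{X\times\Gamma}/\mathfrak m^{k/m}$. So $\ell_k\ge\binom{k/m+n}{n+1}$, which proves (5.4).

For $0\ne f\in R_k$, let $\lambda(f)$ be the least integer $\lambda\ge0$ such that $f$ has a lift $\tilde f\in R_k\otimes\mathcal O$ with $z^\lambda\tilde f\in\Lambda_k$. Such a lift satisfies
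$$w_i(\tilde f)\ge k\tau_i-\lambda(f)\quad\text{for all }i.\tag{5.5}$$

By the elementary divisor theorem, $R_k\otimes\mathcal O$ has a basis $(\tilde g_j)$ such that $(z^{\lambda_j}\tilde g_j)$ is a basis of $\Lambda_k$. The set $\{f:\lambda(f)\le a\}\cup\{0\}$ is the span of the $\tilde g_j(0)$ with $\lambda_j\le a$. These subspaces form a flag, and every basis $(f_j)$ of $R_k$ compatible with this flag satisfies
$$\sum_j\lambda(f_j)=\ell_k.\tag{5.6}$$

**Lemma 5.2.** *For each $i\ne0$ there is a nontrivial valuation $v_i$ on $X$ with $A(v_i)\le A_i$, $c(v_i)\subset Z_i$, and*
$$v_i(f)\ge k\tau_i-\lambda(f)\qquad(0\ne f\in R_k).\tag{5.7}$$
*Moreover $0\notin P$. For $i\in P$, the valuation $v_i$ is optimal and $S(v_i)=\tau_i-e$.*

*Proof.* Let $\mathfrak c_p=\{w_i\ge p\}\subset\mathcal O_{X\times\Gamma}$ and $\mathfrak b_p=\mathfrak c_p\mathcal O_X$. Then $\mathfrak b_\bullet$ is a graded sequence, and $\mathfrak b_p\supset I_{Z_i}^{d_ip}\neq0$.

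Let $0<a<\operatorname{lct}(\mathfrak b_p)$ be rational. By inversion of adjunction [KM, Thm. 5.50], the pair $(X\times\Gamma,X+\mathfrak c_p^a)$ is plt near $X$. Evaluating at $w_i$ gives $A_i\ge ap$. Thus $\operatorname{lct}(\mathfrak b_\bullet)\le A_i$.

By (T4) there is $v_i$ with $A(v_i)\le A_i$ and $v_i(\mathfrak b_p)\ge p$ for all $p$. Its centre lies in $Z_i$. Applying the last inequality to $\tilde f^{d_i}$ gives $v_i(\tilde f|_X)\ge w_i(\tilde f)$. Together with (5.5), this proves (5.7).

Sum (5.7) over a basis compatible with the flag. By (5.3) and (5.6) we get $S(v_i)\ge\tau_i-e$. Therefore
$$A_i\ge A(v_i)\ge\delta S(v_i)\ge\delta(\tau_i-e)\qquad(i\ne0).\tag{5.8}$$
For $i=0$ we have $A_0-\delta(\tau_0-e)=\delta e>0$. Lemma 5.1 now forces $0\notin P$, and equality throughout (5.8) for $i\in P$. ∎

### 5.3. The equality case

Fix $i\in P$ and write $v=v_i$ and $\tau=\tau_i$. By (5.7), $k\tau-v(f)\le\lambda(f)$. The key point is that valuative inequalities involving $\lambda(f)$ remain true with this smaller quantity in its place.

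**Lemma 5.3.** *Let $v'$ be the trivial valuation or a valuation with $A(v')<\infty$. Let $\alpha\in\mathbb R$ and $\beta>0$. Suppose that*
$$v'(f)\ge\alpha k-\beta\lambda(f)$$
*for all $k$ and all $0\ne f\in R_k$. Then, for all such $f$,*
$$v'(f)\ge\alpha k-\beta\big(k\tau-v(f)\big).$$

*Proof.* For $0\neq f\in R_k$ put
$$\chi(f)=v(f)-k\tau+\beta^{-1}\big(\alpha k-v'(f)\big).$$
We must show that $\chi\le0$. The function $\chi$ is additive under products. Since $v\geq0$ and $T(v')<\infty$, there is $C$ with $\chi\ge-Cp$ on $R_{pm}\setminus\{0\}$ for all $p$. The hypothesis and (5.7) give
$$v(f)\ge k\tau-\lambda(f)+\max\{\chi(f),0\}.\tag{5.9}$$

Suppose that $\chi(s)>0$ for some $s\in R_l$ with $m\mid l$. Replacing $s$ by a power, we may assume that $\chi(s)\ge C+1$. Let $k=p(l+m)$ and $U=s^pR_{pm}\subset R_k$. Every nonzero element of $U$ has $\chi\ge p$.

Any two flags in a vector space admit a common compatible basis. So we can choose a basis $(f_j)$ of $R_k$ which is compatible with the $\lambda$-flag and contains a basis of $U$. Summing (5.9) gives
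$$\sum_jv(f_j)\ge kN_k\tau-\ell_k+pN_{pm}.$$
Divide by $kN_k$ and let $p\to\infty$. This yields
$$S(v)\ge\tau-e+\frac{m^n}{(l+m)^{n+1}},$$
contradicting Lemma 5.2. ∎

**Proposition 5.4.** *(a) For every basis $(\sigma_a)$ of $W_k(v)$,*
$$\frac1k\log\sum|\sigma_a|^2=\frac1m\log\sum|s_a^0|^2+O(1).$$

*(b) $Z_j=c(v)$ for all $j\in P$.*

*Proof.* We apply Lemma 5.3 four times.

*Step 1.* Take $v'$ trivial, $\alpha=0$ and $\beta=1$. We get $v(f)\le k\tau$, so $T(v)\le\tau$. Each nonzero $s_a^0$ has $\lambda(s_a^0)=0$, because $s_a\in\Lambda_m$. Hence $v(s_a^0)\ge m\tau$. It follows that $T(v)=\tau$ and $(s_a^0)^{k/m}\in W_k(v)$. This proves the inequality $\ge$ in (a).

*Step 2.* Let $\mathfrak a_0\subset\mathcal O_X$ be the ideal generated by the $s_a^0$, so that $\mathfrak a_0\mathcal O_{E_0}=\mathcal O(-mD|_{E_0})$. Put $G=\mathcal X_0-E_0$. For a lift $\tilde f$ as in (5.5), the divisor
$$\pi^*\operatorname{div}\tilde f+\lambda(f)G-kD$$
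is effective near $\mathcal X_0$ and does not contain $E_0$. Restrict it to $E_0$, which is birational to $X$. For every divisorial valuation $v'$ on $X$ we obtain
$$v'(f)\ge\frac km\,v'(\mathfrak a_0)-\lambda(f)\,v'(G|_{E_0}).$$
Apply Lemma 5.3 with $\alpha=v'(\mathfrak a_0)/m$ and $\beta=1+v'(G|_{E_0})$. A nonzero $f\in W_k(v)$ has $v(f)=k\tau$, so $v'(f)\ge\frac kmv'(\mathfrak a_0)$. On a log resolution of $\mathfrak a_0$, these inequalities say that $|f|^2\le C(\sum|s_a^0|^2)^{k/m}$. This completes (a).

*Step 3.* For $j\in P$ take $v'=v_j$, $\alpha=\tau_j$ and $\beta=1$. The hypothesis of Lemma 5.3 is (5.7), so
$$v_j(f)\ge k(\tau_j-\tau)+v(f).$$
Choosing $f$ with $v_j(f)=0$ gives $\tau_j\le\tau$. By symmetry in $i$ and $j$, we get $\tau_j=\tau$, and then $v_j=v$.

*Step 4.* Let $v'$ be the order of vanishing on $X$ at the generic point of $Z_i$. By Izumi's inequality there is $\kappa>0$ such that $w_i$ is at most $\kappa$ times the order of vanishing along $Z_i$ on $X\times\Gamma$. Restriction to $X$ can only increase this order. So (5.5) gives
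$$\kappa v'(f)\ge w_i(\tilde f)\ge k\tau-\lambda(f).$$
By Lemma 5.3, $\kappa v'(f)\ge v(f)$. Thus every section in $R_k$ that vanishes on $c(v)$ also vanishes on $Z_i$. Taking $k$ large gives $Z_i\subset c(v)$. The reverse inclusion is in Lemma 5.2. Since $i\in P$ was arbitrary, Step 3 gives (b). ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Let $v$ be as in §5.3, and let $E$ be the divisor given by Lemma 2.1. Part (1) follows from (4.3) and Proposition 5.4(a).

By (5.1) and Proposition 5.4(b), $\nu$ has support $c(E)$ and gives no mass to its proper subvarieties. By Lemma 4.2, $\mu(c(E))=1$, and $\mu$ gives no mass to those subvarieties either. Since $\nu\le C\mu$, the support of $\mu$ is all of $c(E)$. This proves (2).

For (3), recall that $S(E)\le\frac n{n+1}T(E)$ [Fu, Prop. 2.1]. If $\gamma\ge\frac n{n+1}\delta$, then $\gamma T(E)\ge A(E)$. By (1), every local section $f$ of $\mathcal I(\gamma\psi)$ near the centre satisfies $\operatorname{ord}_Ef>\gamma T(E)-A(E)\ge0$. Hence $f$ vanishes on $c(E)$. ∎

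**Proof of Theorem B.** By Lemma 2.1 there is an optimal divisor $E'$ with centre $Z$. Apply Proposition 3.1 to $E'$ and $I_Z$:
$$c(1-\delta)\int|I_Z|^2d\mu_t\le(\delta-t)S(E').$$
This is (3). It shows that every blow-up limit satisfies $c(E)=\operatorname{supp}\mu\subset Z$. Since $E$ is optimal, we also have $Z\subset c(E)$. This proves (1).

For (2), fix $f\in C^\infty(X,\mathbb R)$. For each $\epsilon$, the function $t\mapsto F(t,\epsilon)$ is concave, being an infimum of concave functions. It is bounded near $t=\delta$, by (4.2) and the inequality $|F(t,\epsilon)-F(t)|\le|\epsilon|\,\|f\|_\infty$. So it has a finite limit as $t\to\delta$. By Lemma 3.2(b), for $0<\epsilon\le\epsilon_0$,
$$\Big|\int f\,d\mu_t-\frac{F(t,\epsilon)-F(t,0)}\epsilon\Big|\le C\epsilon$$
uniformly in $t$. Hence the upper and lower limits of $\int f\,d\mu_t$ differ by at most $2C\epsilon$. Letting $\epsilon\to0$ shows that $\mu_t$ converges. The limit has support $Z$ by (1) and Theorem A.

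Sharpness of the rate is proved below. ∎

**Proof of Corollary C.** Theorems A and B give $Z\subset\mathcal V$. This also holds for Nadel's original sequential definition of $\mathcal V$, used in [FS], because $\operatorname{supp}\mu\subset\mathcal V$ by [N2, Prop. 4.1].

Nadel's identity [FS, §2] reads
$$\int\langle\mathbf m,\xi\rangle\,d\mu_t=\frac t{(1-t)V}\mathrm{Fut}(v_\xi).\tag{6.1}$$
Letting $t\to\delta$ shows that $Q$ is the barycentre of $\mathbf m_*\mu$. This measure has support $\mathbf m(Z)$.

By uniqueness, $Z$ is invariant under $\operatorname{Aut}(X)$. The set $\mathbf m(Z)$ is convex. Indeed, take an equivariant projective resolution $p:\tilde Z\to Z$ and an invariant Fubini–Study form $\omega'$ on it. Apply the Atiyah–Guillemin–Sternberg convexity theorem to $p^*\omega+\epsilon\omega'$, and let $\epsilon\to0$.

A probability measure with compact convex support has its barycentre in the relative interior of that support. So $Q\in\operatorname{relint}\mathbf m(Z)$. In the toric case the irreducible invariant subvariety $Z$ is an orbit closure. Thus $\mathbf m(Z)$ is the face containing $Q$ in its relative interior. ∎

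**Sharpness in Theorem B(3).** In the toric case, let $h(y)=1-\langle y,\xi\rangle\ge0$ be the affine function defining a facet that contains $Q$. By (6.1),
$$\int h\circ\mathbf m\,d\mu_t=\frac{\delta-t}{\delta(1-t)}.$$
The smooth nonnegative function $h\circ\mathbf m$ vanishes on the submanifold $Z$. It is therefore at most $C|I_Z|^2$, and so $\int|I_Z|^2d\mu_t\ge c(\delta-t)$. ∎

**Proof of Corollary D.** If $Z$ is a divisor, then $c(E)=Z$ forces $\operatorname{ord}_E=\operatorname{ord}_Z$. Theorem A(1) then determines the singularity type of $\psi$.

For the two surfaces, $\delta=6/7$ and $\delta=21/25$ respectively [S1, L1]. On the first, $\operatorname{vol}(L-xC_0)=9-(1+x)^2$ for $0\le x\le2$. On the second, this volume is $7-2x-x^2$ for $0\le x\le1$ and $(3-x)^2$ for $1\le x\le3$. The formula $S(C_0)=V^{-1}\int\operatorname{vol}(L-xC_0)\,dx$ gives $7/6$ and $25/21$. So $C_0$ is optimal in both cases, and $Z\subset C_0$.

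The subvariety $Z$ is invariant under the torus, and under the involution exchanging the two torus-fixed points of $C_0$. Hence $Z=C_0$.

On the first surface, $T(C_0)=2$ and $L-2C_0$ is base point free. So $\psi=2\log|s_{C_0}|^2+O(1)$, where $s_{C_0}$ defines $C_0$.

On the second surface, $T(C_0)=3$ and $L-3C_0\sim2C_1+2C_2$. So $W_k(C_0)$ is spanned by $s^k$, where $s\in R_1$ has divisor $3C_0+2C_1+2C_2$. The function $\psi-\log|s|^2$ is bounded, and is psh off this divisor. It therefore extends to a psh function on $X$ and is constant. Thus all limit currents equal $[\operatorname{div}s]$.

In both cases the divisor has simple normal crossing support, so the multiplier ideal is obtained by rounding down. ∎
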